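\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}

\begin{document}
\title[Rigidity of Hamiltonian stationary graphs]
{Rigidity of entire Hamiltonian stationary Lagrangian graphs in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Bernstein problem for the Hamiltonian stationary equation in dimension two: a smooth solution on $\R^2$ has constant Lagrangian phase, and so is harmonic or quadratic. Nothing is assumed about the Hessian, the phase or the area growth. On an exterior planar domain, the phase has a limit at infinity. In every dimension $n\geq4$ the phase of an entire solution need not be constant. A cubic polynomial is an example, and further examples show that the threshold $(n-2)\pi/2$ in Warren's rigidity theorem cannot be lowered, even if only the constancy of the phase is asked for.
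\end{abstract}

\maketitle

\section{Introduction}
Let $u$ be a smooth function on a domain $\Omega\subset\R^n$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $D^2u$. The gradient graph $\{x+iDu(x)\}$ is a Lagrangian submanifold of $\C^n$. Its induced metric and its phase are
\[
g=I+(D^2u)^2,\qquad \Theta=\sum_{j=1}^n\arctan\lambda_j .
\]
The Hamiltonian stationary equation is the fourth order equation
\begin{equation}\label{HS}
\Delta_g\Theta=\frac{1}{\sqrt{\det g}}\,\partial_j\left(\sqrt{\det g}\,g^{jk}\partial_k\Theta\right)=0 .
\end{equation}

Our main result classifies its entire solutions in the plane.

\begin{theorem}\label{main}
Let $u$ be a smooth solution of \eqref{HS} on $\R^2$. Then $\Theta$ is constant. Consequently, $u$ is a harmonic function or a polynomial of degree at most two.
\end{theorem}

Equation \eqref{HS} says that the graph is a critical point of the volume under compactly supported variations of $u$. This variational problem was introduced by Oh \cite{Oh}, and it underlies the work of Schoen-Wolfson \cite{SW} on minimizing area among Lagrangian surfaces. The mean curvature vector of the graph is $J\nabla\Theta$, so the solutions with constant phase are the minimal ones, the special Lagrangian graphs of Harvey-Lawson \cite{HL}. The Bernstein problem for \eqref{HS} asks whether every entire solution is of this kind. Theorem \ref{main} gives an affirmative answer for surfaces. Its last assertion is then Fu's classification \cite{Fu} of entire special Lagrangian graphs in $\C^2$.

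The answer was known under additional hypotheses. Mese \cite{Me} proved that a complete oriented Lagrangian stationary surface in $\C^2$ is minimal if it has quadratic area growth, one end and finite topological type. Warren \cite{Wa} proved in all dimensions that an entire solution of \eqref{HS} has constant phase if $D^2u$ is bounded from below. Using a theorem of Yuan \cite{Y}, he deduced that $u$ is quadratic if
\begin{equation}\label{super}
\Theta\geq\frac{(n-2)\pi}{2}+\delta\quad\text{for some }\delta>0.
\end{equation}
To our knowledge, even the case $n=2$, $\Theta>0$ has remained open. None of these hypotheses follows from the equation: the solution $u=e^{x_1}\cos x_2$ is not semiconvex, has phase zero, and its graph has faster than quadratic area growth.

Our strategy comes from the rigidity theory of self-shrinking solutions. There too the phase solves a linear elliptic equation with no zeroth order term, and Chau-Chen-Yuan \cite{CCY} showed that it is constant by comparison with an explicit barrier. This needs some control of the coefficients. W.~Wang \cite{W} dispensed with such control for convex solutions. He first extracted a priori estimates from the equation and then assembled the barrier from the unknown solution itself; see also Pan-Wang \cite{PW}. We follow these two steps. In the self-shrinking case, however, the good sign is supplied by a drift term $-\frac12x\cdot D$, and \eqref{HS} has no such term.

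We obtain the good sign from the curvature of the Poincar\'e metric. If $\Theta$ is not constant, then the graph is conformally the unit disc, and its projection to the $x$-plane is an injective map $f$ of the disc. We show that $f$ obeys a distortion estimate of Koebe type wherever $\Theta$ stays away from zero. As a result, a small power of
\[
\Lambda=\frac{(1-|z|^2)\,|f_z|}{\cos(\Theta/2)}
\]
is strictly superharmonic on the set where $\Theta$ is close to a positive supremum. This compensates for the Laplacian of $\log(1+|x|^2+\Lambda^2)$, and the sum is the desired barrier. The first order system that we use is a form of the Dirac equation in the Weierstrass representation of H\'elein-Romon \cite{HR}. When $\Theta$ is constant, $f$ is harmonic, and the distortion estimate goes back to Clunie and Sheil-Small \cite{CS}. For variable $\Theta$ we prove it by Zalcman's rescaling method \cite{Z} and an elementary topological lemma.

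The barrier is constructed locally, so it can also be used on a single end. This gives an analogue of Bers' theorem \cite{B} on exterior minimal graphs. Radial solutions on exterior domains were studied by Chen-Warren \cite{CW}.

\begin{theorem}\label{ext}
Let $u$ be a smooth solution of \eqref{HS} outside a compact subset of $\R^2$. Then $\Theta(x)$ has a limit as $|x|\to\infty$. If the limit is not zero, then the end of the graph is conformally a punctured disc, and the tangent planes of the graph converge at infinity.
\end{theorem}

In higher dimensions the Bernstein problem has a negative answer.

\begin{theorem}\label{ex}
The polynomial
\begin{equation}\label{cubic}
u=\frac12\left(x_1^2+x_2^2+x_3^2\right)x_4-\frac16x_4^3
\end{equation}
solves \eqref{HS} on $\R^4$ with phase $2\arctan x_4$. Moreover, let $n\geq4$, and let $\mathcal I$ be a nonempty open interval of length at most $2\pi$ whose closure lies in $\left(-\frac{(n-2)\pi}{2},\frac{(n-2)\pi}{2}\right)$. Then \eqref{HS} has a real analytic solution on $\R^n$ with $\Theta(\R^n)=\mathcal I$.
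\end{theorem}

Thus for $n\geq 4$ the phase is not forced to be constant by a small oscillation, nor by \eqref{super} with any negative $\delta$. The examples are swept out by paraboloids. This ansatz is due to Joyce \cite{Jo} for special Lagrangian submanifolds, and was used by Joyce-Lee-Tsui \cite{JLT} for translating solitons. We do not decide the case $n=3$.

Section 2 contains the proof of Theorem \ref{main}. The other two theorems are proved in Section 3.

\section{Proof of Theorem \ref{main}}
The construction of the barrier takes four lemmas. Throughout this section, $u$ is a smooth solution of \eqref{HS} on a domain $\Omega\subset\R^2$. We identify $\R^2$ with $\C$ and write $\D$ for the open unit disc.

\begin{definition}
A \textbf{chart} is a smooth, injective, orientation preserving conformal map $f$ from an open set $A\subset\C$ into $(\Omega,g)$.
\end{definition}

So a chart is a complex valued function $f=x_1+ix_2$ of $z\in A$. It is not holomorphic in general, but its Jacobian is positive:
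\begin{equation}\label{jac}
|f_{\bar z}|<|f_z|.
\end{equation}
We regard $\Theta$ as a function of $z$. It takes values in $(-\pi,\pi)$, and \eqref{HS} becomes $\Theta_{z\bar z}=0$.

The first lemma expresses the Lagrangian condition in a chart. Put $x=x_1+ix_2$ and $v=u_{x_1}+iu_{x_2}$, and define two complex valued $1$-forms on $\Omega$ by
\begin{equation}\label{forms}
\omega_1=\cos\frac\Theta2\,dx+\sin\frac\Theta2\,dv,\qquad
\omega_2=-\sin\frac\Theta2\,dx+\cos\frac\Theta2\,dv .
\end{equation}

\begin{lemma}\label{lem1}
In any chart, $f^*\omega_1=P\,dz$ and $f^*\omega_2=Q\,d\bar z$ for smooth functions $P$ and $Q$ satisfying
\begin{gather}
f_z=P\cos\frac\Theta2,\qquad f_{\bar z}=-Q\sin\frac\Theta2,\label{df}\\
P_{\bar z}=-\frac12\Theta_zQ,\qquad Q_z=\frac12\Theta_{\bar z}P.\label{dirac}
\end{gather}
The function $P$ has no zeros, and
\begin{equation}\label{QP}
|Q|\leq|P|\cot\frac\Theta2\qquad\text{wherever }\Theta>0.
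\end{equation}
\end{lemma}

\begin{proof}
At a given point, let $e_1$ and $e_2=ie_1$ be Euclidean unit eigenvectors of $D^2u$, with eigenvalues $\tan\theta_1$ and $\tan\theta_2$, where $|\theta_j|<\pi/2$. The vectors $E_j=\cos\theta_j\,e_j$ form a positively oriented $g$-orthonormal basis, and
\[
dx(E_j)=\cos\theta_j\,e_j,\qquad dv(E_j)=\sin\theta_j\,e_j .
\]
Set $\gamma=(\theta_1-\theta_2)/2$. Since $\Theta=\theta_1+\theta_2$, we find
\begin{align*}
\omega_1(E_1)&=\cos\gamma\,e_1,&\omega_1(E_2)&=i\cos\gamma\,e_1,\\
\omega_2(E_1)&=\sin\gamma\,e_1,&\omega_2(E_2)&=-i\sin\gamma\,e_1 .
\end{align*}
Hence $\omega_1$ has type $(1,0)$ and $\omega_2$ has type $(0,1)$ for the conformal structure of $g$. This defines $P$ and $Q$. From \eqref{forms} we get
\[
dx=\cos\frac\Theta2\,\omega_1-\sin\frac\Theta2\,\omega_2,\qquad
d\omega_1=\frac12d\Theta\wedge\omega_2,\qquad
d\omega_2=-\frac12d\Theta\wedge\omega_1 .
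\]
These identities are \eqref{df} and \eqref{dirac}. The last assertion follows from \eqref{jac} and \eqref{df}.
\end{proof}

We are going to blow up a sequence of charts. The limit may have rank one, so Hurwitz's theorem is not available. The next lemma shows that a single component of the limit can already obstruct injectivity.

\begin{lemma}\label{lem2}
Let $(p_k,q_k)$ be smooth maps from the disc $\{|\zeta|\leq10\}\subset\C$ to $\R^2$ such that $p_k\to\im e^\zeta$ in $C^1$. Then $(p_k,q_k)$ is not injective for large $k$.
\end{lemma}

\begin{proof}
Let $\mathcal R=[1,2]\times[-\pi/2,5\pi/2]$ and $p(r,t)=r\sin t$. We first show that $(p,q)$ is not injective on $\mathcal R$ for any continuous function $q$.

Put $m(\tau)=\min\{\tau,\pi-\tau\}$. Move an ordered pair $(a,b)$ of points of $\mathcal R$ along the following five paths in succession:
\[
\begin{array}{lll}
a=(1,-m(\tau)), & b=(1,\pi+\tau), & \tau\text{ from }0\text{ to }\pi;\\[2pt]
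a=(1,\tau), & b=(1,2\pi+m(\tau)),\quad & \tau\text{ from }0\text{ to }\pi;\\[2pt]
a=(r,\pi), & b=(1,2\pi), & r\text{ from }1\text{ to }2;\\[2pt]
a=\left(2,\pi-\arcsin\left(\tfrac12\sin t\right)\right),\quad & b=(1,t), & t\text{ from }2\pi\text{ to }0;\\[2pt]
a=(r,\pi), & b=(1,0), & r\text{ from }2\text{ to }1.
\end{array}
\]
At every moment $a\neq b$ and $p(a)=p(b)$. The motion starts at $a=(1,0)$, $b=(1,\pi)$ and ends with these two points interchanged. So $q(a)-q(b)$ vanishes at some moment, and $(p,q)$ is not injective.

Now define, with the principal branch of the logarithm,
\[
\Phi_k(\zeta)=\zeta+\log\left(1+ie^{-\zeta}\left(p_k(\zeta)-\im e^\zeta\right)\right).
\]
Then $\im e^{\Phi_k}=p_k$, and $\Phi_k$ tends to the identity in $C^1$. The set $\{\log r+it:(r,t)\in\mathcal R\}$ lies in $\{|\zeta|<9\}$. For large $k$, therefore, $\Phi_k$ is an embedding whose image contains this set. The map $(p_k,q_k)\circ\Phi_k^{-1}(\log r+it)$ has first component $r\sin t$, so it is not injective.
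\end{proof}

We can now prove the distortion estimate.

\begin{lemma}\label{lem3}
For every $\delta\in(0,\pi)$ there is a constant $K=K(\delta)$, independent of $u$ and $\Omega$, with the following property. If $f$ is a chart defined on $\D$ and $\Theta\geq\delta$ on $\D$, then
\[
|P_z(0)|\leq K|P(0)|.
\]
\end{lemma}

\begin{proof}
The function $\pi-\Theta$ is positive and harmonic in $\D$, and it is at most $\pi\cos(\Theta/2)$. By Harnack's inequality and the interior estimates for harmonic functions,
\begin{equation}\label{dtheta}
|D^j\Theta|\leq C_j\cos\frac{\Theta(z')}{2}\quad\text{on }\{|z|\leq\tfrac12\},\quad\text{for all }j\geq1\text{ and }|z'|\leq\tfrac12 .
\end{equation}
Here $D^j$ refers to the variable $z$. In the same way \eqref{QP} gives
\begin{equation}\label{Qc}
|Q|\leq C(\delta)\,|P|\cos\frac{\Theta(z')}{2}\quad\text{on }\{|z|\leq\tfrac12\},\quad\text{for all }|z'|\leq\tfrac12 .
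\end{equation}
In view of \eqref{dirac}, it follows that
\begin{equation}\label{dbarP}
|P_{\bar z}|\leq C(\delta)|P|\quad\text{on }\{|z|\leq\tfrac12\}.
\end{equation}

Suppose that the lemma is false. Then there is a sequence of solutions and charts $f_k$, with associated functions $\Theta_k\geq\delta$, $P_k$ and $Q_k$, such that
\[
M_k=\max_{|z|\leq1/2}\left(\tfrac12-|z|\right)\left|\frac{\partial_zP_k}{P_k}\right|\longrightarrow\infty .
\]
Let the maximum be attained at $z_k$, and set
\[
r_k=\frac{P_k(z_k)}{\partial_zP_k(z_k)}\in\C,\qquad c_k=\cos\frac{\Theta_k(z_k)}{2}\in(0,1).
\]
Note that $|r_k|=(\frac12-|z_k|)/M_k\to0$. For $|\zeta|<M_k$ the point $z=z_k+r_k\zeta$ satisfies $|z|<\frac12$. Define $\tilde\Theta_k(\zeta)=\Theta_k(z)$ and
\[
\tilde f_k(\zeta)=\frac{f_k(z)-f_k(z_k)}{c_kr_kP_k(z_k)},\qquad
\tilde P_k(\zeta)=\frac{P_k(z)}{P_k(z_k)},\qquad
\tilde Q_k(\zeta)=\frac{\bar r_kQ_k(z)}{c_kr_kP_k(z_k)} .
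\]
Equations \eqref{df} and \eqref{dirac} turn into
\begin{gather}
\partial_\zeta\tilde f_k=\frac{1}{c_k}\tilde P_k\cos\frac{\tilde\Theta_k}2,\qquad
\partial_{\bar\zeta}\tilde f_k=-\tilde Q_k\sin\frac{\tilde\Theta_k}2,\label{df2}\\
\partial_{\bar\zeta}\tilde P_k=-\frac{c_k}{2}(\partial_\zeta\tilde\Theta_k)\,\tilde Q_k,\qquad
\partial_\zeta\tilde Q_k=\frac1{2c_k}(\partial_{\bar\zeta}\tilde\Theta_k)\,\tilde P_k.\label{dirac2}
\end{gather}
By \eqref{dtheta} with $z'=z_k$,
\begin{equation}\label{small}
c_k^{-1}\left(\tilde\Theta_k-\tilde\Theta_k(0)\right)\longrightarrow0\quad\text{in }C^\infty_{\rm loc}(\C).
\end{equation}
We have $\tilde P_k(0)=\partial_\zeta\tilde P_k(0)=1$. The choice of $z_k$, \eqref{dbarP} and \eqref{Qc} give, respectively,
\[
\left|\frac{\partial_\zeta\tilde P_k}{\tilde P_k}\right|\leq\frac1{1-|\zeta|/M_k},\qquad
\left|\frac{\partial_{\bar\zeta}\tilde P_k}{\tilde P_k}\right|\leq C|r_k|,\qquad
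|\tilde Q_k|\leq C|\tilde P_k| .
\]
So $\tilde P_k$, $1/\tilde P_k$ and $\tilde Q_k$ are locally uniformly bounded. The lower order coefficients of the elliptic system \eqref{dirac2} tend to zero in $C^\infty_{\rm loc}$. By interior estimates, a subsequence of $(\tilde P_k,\tilde Q_k)$ converges in $C^\infty_{\rm loc}(\C)$ to a pair $(\tilde P,\tilde Q)$, where $\tilde P$ is holomorphic without zeros and $\tilde Q$ is antiholomorphic.

The entire function $\tilde P'/\tilde P$ is bounded and equals $1$ at the origin. By Liouville's theorem, $\tilde P=e^\zeta$. Since $|\tilde Q|\leq C|e^\zeta|$, the same theorem shows that $\tilde Q$ is a constant multiple of $e^{\bar\zeta}$. We may assume that $\tilde\Theta_k(0)$ converges. Then \eqref{df2} and \eqref{small} imply
\[
\tilde f_k\longrightarrow e^\zeta+\mu e^{\bar\zeta}-1-\mu\quad\text{in }C^1_{\rm loc}(\C)
\]
for some $\mu\in\C$.

The real linear map $s\mapsto s+\mu\bar s$ of $\C$ is not zero. Hence one of the two real components of the limit has the form $\im(ce^\zeta)+\mathrm{const}$ with $c\neq0$. After translations in the domain and in the target, and possibly an interchange of the components, the maps $\tilde f_k$ satisfy the hypothesis of Lemma \ref{lem2}. But they are injective, a contradiction.
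\end{proof}

For $z_0\in\D$ and $0<r<1$, let
\[
D(z_0,r)=\left\{z\in\D:\left|\frac{z-z_0}{1-\bar z_0z}\right|<r\right\}.
\]
For a chart defined on an open set $A\subset\D$, let
\[
\Lambda=(1-|z|^2)\,|P|.
\]
This is a smooth positive function. Up to a constant factor it is the length of $f^*\omega_1$ in the Poincar\'e metric. So it transforms as a scalar when the chart is composed with an automorphism of $\D$.

\begin{lemma}\label{lem4}
For every $\delta\in(0,\pi)$ there are constants $\eta,\alpha\in(0,1)$ and $B>0$, depending only on $\delta$, with the following property. Let $f$ be a chart defined on $A\subset\D$, and set
\begin{equation}\label{barrier}
w=\log\left(1+|f|^2+\Lambda^2\right)+B\Lambda^\alpha .
\end{equation}
Suppose that $D(z_0,\frac12)\subset A$, and that $\Theta\geq\delta$ and $\osc\Theta\leq\eta$ on $D(z_0,\frac12)$. Then $w_{z\bar z}(z_0)\leq0$.
\end{lemma}

\begin{proof}
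By the invariance just noted, we may take $z_0=0$. All quantities below are evaluated at $0$, and all constants depend only on $\delta$. As $\Theta$ is harmonic,
\[
|\Theta_z|+|\Theta_{zz}|\leq C\eta .
\]
Lemma \ref{lem3}, applied to the chart $z\mapsto f(z/2)$, gives $|P_z|\leq C|P|$. By \eqref{QP} we have $|Q|\leq C|P|$. From \eqref{dirac},
\[
P_{\bar z}=-\frac12\Theta_zQ,\qquad P_{z\bar z}=-\frac12\Theta_{zz}Q-\frac14|\Theta_z|^2P ,
\]
and so $|P_{\bar z}|+|P_{z\bar z}|\leq C\eta|P|$. It follows that $\rho=\log\Lambda$ satisfies $|\rho_z|\leq C_1$ and
\[
\left|\rho_{z\bar z}+1\right|=\left|\re\left(\frac{P_{z\bar z}}P-\frac{P_zP_{\bar z}}{P^2}\right)\right|\leq C_1\eta .
\]
Choose $\eta,\alpha\in(0,1)$ with $C_1\eta\leq\frac12$ and $\alpha C_1^2\leq\frac14$. Then
\begin{equation}\label{good}
(\Lambda^\alpha)_{z\bar z}=\alpha\Lambda^\alpha\left(\rho_{z\bar z}+\alpha|\rho_z|^2\right)\leq-\frac\alpha4\Lambda^\alpha .
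\end{equation}
The same formula with exponent $2$ gives $(\Lambda^2)_{z\bar z}\leq C\Lambda^2$.

At the origin $\Lambda=|P|$. So \eqref{jac} and \eqref{df} yield $|f_{\bar z}|<|f_z|\leq\Lambda$ and
\[
|f_{z\bar z}|\leq|P_{\bar z}|+\frac12|\Theta_{\bar z}||P|\leq C\Lambda .
\]
Hence
\[
(|f|^2)_{z\bar z}=|f_z|^2+|f_{\bar z}|^2+2\re\left(\bar ff_{z\bar z}\right)\leq C\Lambda\left(\Lambda+|f|\right).
\]
Writing $S=1+|f|^2+\Lambda^2$, we arrive at
\begin{equation}\label{bad}
(\log S)_{z\bar z}\leq\frac{S_{z\bar z}}S\leq C_2\frac{\Lambda}{\sqrt S}\leq C_2\min\{1,\Lambda\}\leq C_2\Lambda^\alpha .
\end{equation}
By \eqref{good} and \eqref{bad}, the lemma holds with $B=4C_2/\alpha$.
\end{proof}

Since $w\geq\log(1+|x|^2)$, the barrier tends to infinity with $|x|$ no matter how $u$ behaves. We can now compare it with the phase.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\Theta$ is not constant. Replacing $u$ by $-u$ preserves $g$ and changes the sign of $\Theta$, so we may assume
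\[
\theta_0=\sup_{\R^2}\Theta\in(0,\pi].
\]
The simply connected Riemann surface $(\R^2,g)$ carries the bounded nonconstant harmonic function $\Theta$. By the uniformization theorem there is a chart $f$ from $\D$ onto $\R^2$.

Take $\delta=\theta_0/2$, let $\eta$ and $w$ be as in Lemma \ref{lem4}, and put
\[
\sigma=\frac13\min\{\eta,\delta\},\qquad U=\{z\in\D:\Theta(z)>\theta_0-\sigma\}.
\]
The set $U$ is open and nonempty. Let $z_0\in U$. Harnack's inequality for the nonnegative harmonic function $\theta_0-\Theta$ on $\D$ gives
\[
0\leq\theta_0-\Theta\leq3\left(\theta_0-\Theta(z_0)\right)<\min\{\eta,\delta\}\quad\text{on }D(z_0,\tfrac12).
\]
So Lemma \ref{lem4} applies at $z_0$. Thus $w$ is superharmonic in $U$.

Fix $\varepsilon>0$. The function $\Theta-\varepsilon w$ is subharmonic in $U$. It is at most $\theta_0-\sigma$ on $\partial U\cap\D$, because $w\geq0$. As $f$ is a homeomorphism onto $\R^2$, we have $|f(z)|\to\infty$, and hence $\Theta-\varepsilon w\to-\infty$, as $|z|\to1$. By the maximum principle,
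\[
\Theta\leq\theta_0-\sigma+\varepsilon w\quad\text{in }U.
\]
Sending $\varepsilon$ to $0$ contradicts the definition of $U$. Therefore $\Theta$ is constant.

If $\Theta=0$, then $\lambda_1+\lambda_2=0$ and $u$ is harmonic. If $\Theta\neq0$, write $\lambda_j=\tan\theta_j$ as before. The Hessian of $u\sin\Theta+\frac12|x|^2\cos\Theta$ has the eigenvalues $\cos\theta_2/\cos\theta_1$ and $\cos\theta_1/\cos\theta_2$. By J\"orgens' theorem \cite{J}, a smooth function on $\R^2$ with Hessian determinant $1$ is a quadratic polynomial. Since $\sin\Theta\neq0$, the conclusion follows.
\end{proof}

\section{Proof of Theorem \ref{ext} and Theorem \ref{ex}}
For Theorem \ref{ext} we keep the barrier \eqref{barrier}. The new point is a harmonic correction of the phase, which removes the influence of the inner boundary.

\begin{proof}[Proof of Theorem \ref{ext}]
Restrict $u$ to $\Omega=\{|x|>R\}$ for a large $R$. The Riemann surface $(\Omega,g)$ is doubly connected. So there is a chart $f$ from an annulus $\{r_1<|z|<r_2\}$ onto $\Omega$, where $0\leq r_1<r_2\leq\infty$. We can arrange that $|f(z)|\to\infty$ if and only if $|z|\to r_2$, and that $r_2$ equals $1$ or $\infty$.

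\emph{Case 1. $r_2=1$.} We show that $\Theta\to0$ as $|z|\to1$. If not, then after replacing $u$ by $-u$ if necessary,
\[
\theta_0=\limsup_{|z|\to1}\Theta(z)>0 .
\]
Fix $r_0\in(r_1,1)$. On $A=\{r_0<|z|<1\}$ consider the harmonic functions
\[
b=4\pi\frac{\log|z|}{\log r_0}>0,\qquad H=\theta_0-\Theta+b .
\]
Since $\Theta-b/2<0$ on $\{|z|=r_0\}$, the maximum principle gives $\Theta-b/2\leq\theta_0$ in $A$. Hence
\begin{equation}\label{bH}
0<b\leq2H,\qquad|\Theta-\theta_0|=|b-H|\leq H .
\end{equation}
Also $\inf_AH=0$, by the definition of $\theta_0$.

Take $\delta=\theta_0/2$, and let $\eta$ and $w$ be as in Lemma \ref{lem4}. For $0<\sigma\leq\frac1{10}\min\{\eta,\delta\}$, the set $U=\{z\in A:H(z)<\sigma\}$ is nonempty. By \eqref{bH}, it lies in $\{|z|>r_0^{\sigma/2\pi}\}$. So we can fix $\sigma$ so small that $D(z_0,\frac34)\subset A$ for all $z_0\in U$. Harnack's inequality on this disc and \eqref{bH} give
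\[
|\Theta-\theta_0|\leq H\leq5H(z_0)<5\sigma\quad\text{on }D(z_0,\tfrac12).
\]
By Lemma \ref{lem4}, $w$ is superharmonic in $U$. For $\varepsilon>0$, the function $H+\varepsilon w$ is at least $\sigma$ on $\partial U\cap\D$ and tends to $+\infty$ as $|z|\to1$. So it is at least $\sigma$ in $U$. Sending $\varepsilon$ to $0$ contradicts the definition of $U$.

\emph{Case 2. $r_2=\infty$.} Replace $z$ by $1/z$, so that the end is a punctured disc centered at $0$. The bounded harmonic function $\Theta$ extends harmonically across $0$. In particular it has a limit there.

Suppose that the limit is not zero. We may take it to be positive. By \eqref{QP}, the function $\nu=\overline Q/P$ is bounded near $0$. By \eqref{dirac},
\[
\nu_{\bar z}=\frac12\Theta_z\,\frac{|P|^2+|Q|^2}{P^2},
\]
which is bounded near $0$ as well. The Cauchy transform of $\nu_{\bar z}$ over a small disc is continuous, and it differs from $\nu$ by a bounded holomorphic function on the punctured disc. So $\nu$ has a limit at $0$. In the coordinates $(x,v)$, the tangent plane of the graph is cut out by the equation $\omega_2=\bar\nu\,\overline{\omega_1}$. By \eqref{forms}, this plane depends continuously on $(\Theta,\nu)$. Hence the tangent planes converge.

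A nonzero limit can occur only in Case 2, so the proof is complete.
\end{proof}

The examples come from an ordinary differential equation.

\begin{proof}[Proof of Theorem \ref{ex}]
We first show that every nonempty interval $(c-\frac\ell2,c+\frac\ell2)\subset(-\pi,\pi)$ is the range of the phase of a real analytic solution on $\R^4$.

For $0\leq\kappa\leq1$ and $s>0$, let
\[
F_\kappa(s)=\frac{s^3}{(1-\kappa+\kappa s)^2}-1 .
\]
Then $F_\kappa(1)=0$, and for $s\geq1$,
\[
F_\kappa'(s)=\frac{s^2(3-3\kappa+\kappa s)}{(1-\kappa+\kappa s)^3}\geq1 .
\]
In particular $F_\kappa(s)\geq s-1$ for $s\geq 1$. By dominated convergence,
\[
T(\kappa)=\int_1^\infty\frac{ds}{s\sqrt{F_\kappa(s)}}
\]
is continuous on $[0,1]$. From $F_0=s^3-1$ and $F_1=s-1$ we get $T(0)=\pi/3$ and $T(1)=\pi$. Since $0<\ell\leq2\pi$, we can fix $\kappa\in(0,1]$ with $3T(\kappa)=\pi+\ell$.

Let $h$ solve
\[
h''=2F'_\kappa(h),\qquad h(0)=1,\qquad h'(0)=0 .
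\]
On $[1,\infty)$ we have $1\leq F_\kappa'\leq3/\kappa^2$. So $h$ is an even real analytic function on all of $\R$, with $h\geq1$ and $h''\geq2$. It satisfies $(h')^2=4F_\kappa(h)$, and therefore $\int_\R h^{-1}dt=T(\kappa)$. Define
\[
\theta(t)=\frac c3+\int_0^t\frac{ds}{h(s)},\qquad\beta(t)=-\arctan\frac{h'(t)}2 .
\]
Because $|c|\leq\pi-\ell/2$, we have $|\theta|<|c|/3+(\pi+\ell)/6\leq\pi/2$. Hence $a=\tan\theta$ is real analytic on $\R$. For $(y,t)\in\R^3\times\R$, set
\begin{equation}\label{ansatz}
u(y,t)=\frac12a(t)|y|^2-\frac12\int_0^th(s)\,ds .
\end{equation}

Let us compute the phase of $u$. We have $a'=(1+a^2)/h$ and $a''=2a'(a+\tan\beta)/h$. With $q=a'|y|^2/h\geq0$, this gives
\[
u_{tt}=q(a+\tan\beta)+\tan\beta,\qquad|D_yu_t|^2=q(1+a^2),\qquad D^2_yu=aI .
\]
Taking the Schur complement of the $y$-block,
\begin{align*}
\det\left(I+iD^2u\right)&=(1+ia)^3\left(1+iu_{tt}+\frac{|D_yu_t|^2}{1+ia}\right)\\
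&=(1+ia)^3(1+i\tan\beta)(1+q).
\end{align*}
So $\Theta\equiv3\theta+\beta$ modulo $2\pi$. The two sides agree at $y=0$, where $D^2u$ is diagonal. By continuity,
\[
\Theta=3\theta(t)+\beta(t)\quad\text{on }\R^4 .
\]

Next we compute the metric in the global coordinates $(\xi,t)$ given by $y=\sqrt h\cos\theta\,\xi$. The graph is parametrized by
\[
X(\xi,t)=\left(\sqrt h\,e^{i\theta}\xi,\ t+\frac i2\left(|\xi|^2-h\right)\right)\in\C^3\times\C .
\]
If $e_1,e_2,e_3$ is the standard basis of $\R^3$, then
\[
X_t=(1+i\tan\beta)\left(\frac{ie^{i\theta}\xi}{\sqrt h},\,1\right),\qquad
X_{\xi_j}=\left(\sqrt h\,e^{i\theta}e_j,\ i\xi_j\right).
\]
It follows that
\[
g=\frac{1+|\xi|^2/h}{\cos^2\beta}\,dt^2+h\,|d\xi|^2+(\xi\cdot d\xi)^2,\qquad
\sqrt{\det g}\,g^{tt}=h^{3/2}\cos\beta .
\]
Thus \eqref{HS} holds if and only if $h^{3/2}\cos\beta\,\Theta'$ is constant.

Since $\tan^2\beta=F_\kappa(h)$, we have $h^{3/2}\cos\beta=1-\kappa+\kappa h$. Differentiating, and using $\tan\beta=-h'/2$ and $\Theta'=3/h+\beta'$, we obtain
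\[
\kappa h'=h^{3/2}\cos\beta\left(\frac{3h'}{2h}-\beta'\tan\beta\right)=\frac{h'}2\,h^{3/2}\cos\beta\,\Theta' .
\]
The only zero of $h'$ is $t=0$, so $h^{3/2}\cos\beta\,\Theta'=2\kappa$ on $\R$. Therefore $u$ solves \eqref{HS}, and $\Theta$ is strictly increasing in $t$. Its limits as $t\to\pm\infty$ are
\[
c\pm\frac32T(\kappa)\mp\frac\pi2=c\pm\frac\ell2 ,
\]
as required.

For $c=0$ and $\ell=2\pi$ we can take $\kappa=1$. Then $h=1+t^2$ and $\theta=-\beta=\arctan t$. So $\Theta=2\arctan t$, and \eqref{ansatz} differs from \eqref{cubic} by a linear function.

Finally, let $n>4$ and $\mathcal I=(c-\frac\ell2,c+\frac\ell2)$. By hypothesis, $\ell\leq2\pi$ and $|c|<(\pi-\frac\ell2)+(n-4)\frac\pi2$. So we can write $c=c'+(n-4)\gamma$ with $|c'|\leq\pi-\frac\ell2$ and $|\gamma|<\frac\pi2$. Take the solution on $\R^4$ whose phase has range $(c'-\frac\ell2,c'+\frac\ell2)$, and add $\frac12\tan\gamma\,(x_5^2+\dots+x_n^2)$ to it. The metric acquires a flat factor, and the phase is shifted by $(n-4)\gamma$. This is a solution on $\R^n$ with $\Theta(\R^n)=\mathcal I$.
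\end{proof}

\end{document}
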